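# The surface tension of the uniformly convex ∇φ model is infinitely differentiable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the surface tension of the $\nabla\phi$ interface model is $C^\infty$, and in fact Gevrey, whenever $0<\lambda\le V''\le\Lambda$ almost everywhere. No further regularity or symmetry of $V$ is needed, and the field may be vector-valued. We also show that the Hessian of the finite-volume Dirichlet surface tension converges at rate $L^{-1}(\log L)^C$, uniformly in the tilt. Smoothness extends to nondegenerate potentials of any power growth $r>1$, including the quartic anharmonic crystal.

## 1. Results

Fix $d\ge2$ and $m\ge1$. Let $\mathbb M=\mathbb R^{m\times d}$ and $\mathbb T_L=(\mathbb Z/L\mathbb Z)^d$, with $L\ge3$. For $\phi:\mathbb T_L\to\mathbb R^m$, put $\nabla\phi(x)=(\phi(x+e_i)-\phi(x))_{i\le d}\in\mathbb M$.

Let $\mathcal G\subset\mathcal H:=\ell^2(\mathbb T_L;\mathbb M)$ be the space of gradients. Let $\mathcal G_0$ consist of the gradients of functions vanishing on $\Gamma=\{x:\ x_i=0\text{ for some }i\}$. For a potential $U:\mathbb M\to\mathbb R$ and a tilt $\xi\in\mathbb M$, the periodic surface tension is
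$$
\sigma_L(\xi)=-L^{-d}\log\frac{Z_L(\xi)}{Z_L(0)},\qquad Z_L(\xi)=\int_{\mathcal G}e^{-\sum_xU(\xi+\eta(x))}\,d\eta .
$$
Replacing $\mathcal G$ by $\mathcal G_0$ defines $Z_L^0$ and the Dirichlet surface tension $\sigma^0_L$ of the box $[0,L]^d$. The classical model is $m=1$, $U(A)=\sum_iV(A_i)$.

Our assumption is
$$
U\in C^{1,1}(\mathbb M),\qquad \kappa^{-1}\le D^2U\le1\ \text{ a.e.},\qquad\kappa\ge2. \tag{1}
$$
The case $\lambda\le D^2U\le\Lambda$ reduces to (1) by rescaling the field. This multiplies bounds on $k$-th derivatives by $\Lambda^{k/2}$.

### Previous results

For the classical uniformly convex model, the limit $\sigma=\lim\sigma_L$ exists and is uniformly convex and $C^{1,1}$ [FS, DGI, GOS]. The best further results I know are these.

- Armstrong and Wu [AW] assumed that $V$ is even and $V''$ is Hölder continuous. For some small $\beta>0$, they proved that $\sigma\in C^{2,\beta}_{\rm loc}$ and that the Dirichlet Hessians converge at rate $L^{-\beta}$. They also identified $D^2\sigma(\xi)$ with the homogenized matrix $\bar{\mathbf a}(\xi)$ of the scaling limit.
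- Armstrong and Dario [AD] proved $\sigma\in C^2$ for even, uniformly convex $V\in C^{1,1}$.
- Dario [D] proved $C^{1,1}$ regularity for a class of degenerate superquadratic potentials, leaving $C^2$ regularity open there.
- Renormalization group methods give finitely many higher derivatives for regular, possibly nonconvex potentials, at low temperature and small tilt [AKM, ABKM].

The paper [AW] records the conjecture that $\sigma\in C^\infty$ for regular $V$. It also records Sheffield's stronger conjecture [Sh, §10.1.1] that no regularity of $V$ is needed. To my knowledge, even a third derivative was not known for general smooth uniformly convex $V$.

### New results

**Theorem 1.** Assume (1). Then $\sigma_L$ and $\sigma_L^0$ converge uniformly on $\mathbb M$ to the same function $\sigma$. There are $C=C(d,m)$ and $C'=C'(d,m,\kappa)$ such that the following hold, with all norms in $L^\infty(\mathbb M)$.

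(a) $\sigma\in C^\infty(\mathbb M)$, and $\|D^k\sigma\|\le(\kappa k)^{C\kappa k}$ for every $k\ge2$.

(b) If $k\ge2$ and $L\ge8k$, then $\sigma_L\in C^k$ and $\|D^k\sigma_L-D^k\sigma\|\le L^{-1}(\kappa k\log L)^{C\kappa k}$.

(c) $\|D^2\sigma^0_L-D^2\sigma\|\le C'L^{-1}(\log L)^{C'}$.

**Theorem 2.** In the classical model, let $V\in C^{1,1}_{\rm loc}(\mathbb R)$ satisfy
$$\lambda(1+|t|)^{r-2}\le V''(t)\le\Lambda(1+|t|)^{r-2}\quad\text{a.e.}$$
for some $r>1$ and $0<\lambda\le\Lambda$. Then $\sigma=\lim\sigma_L$ exists and belongs to $C^\infty(\mathbb R^d)$.

Theorem 1(a) proves both conjectures in the uniformly elliptic class. Combined with the identification in [AW], it shows that $\bar{\mathbf a}(\xi)$ is smooth.

Part (c) replaces the small exponent of [AW] by the surface-to-volume ratio, up to logarithms. Other conventions for the volume of the box, or for edges lying inside its boundary, change the Hessian by only $O(1/L)$.

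I do not prove analyticity. Convex potentials with corners, flat pieces or hard cores are also not covered.

### Method

In §3 we convolve the field with Gaussian white noise. This preserves the surface tension and produces a Hamiltonian that is smooth in the directions we need. Cotar, Deuschel and Müller [CDM] used a one-step integration for a different purpose, to gain convexity.

We then differentiate a Langevin dynamics in the tilt and in the noise, as in [AD]. This gives a hierarchy of linearized equations, as in [AFK]. Our dynamics is preconditioned so that its spectral gap does not depend on $L$.

The main estimate is an $\ell^\infty$ bound for the linearized flow (§4). It plays the role of the annealed Calderón–Zygmund estimates of homogenization [DO]. Its proof combines a Schur complement, Meyers' interpolation argument [Me] and Gaussian concentration. As in [Bo], the averaged operator is treated as a Fourier multiplier. The estimate loses powers of $\log L$, which we remove by interpolation in §5. No maximum principle is used.

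## 2. Conventions and dependence on the volume

Until §6, the constants $C,c>0$ depend only on $d,m$. For sites, $|x-y|$ is the sup-distance on the torus. We write $\|\cdot\|_p$ for unnormalized $\ell^p$ norms, $(\cdot,\cdot)$ for the inner product of $\mathcal H$, and $\|\cdot\|_{L^q}$ for probabilistic norms. Elements of $\mathbb M$ are identified with constant fields, which are orthogonal to $\mathcal G$. The letters $E,E'$ denote standard basis matrices of $\mathbb M$.

We use these classical facts about a probability density $e^{-H}$ on a Euclidean space with $D^2H\ge\lambda>0$ [BL, BGL].

- Its marginals satisfy the same lower bound (Prékopa's theorem).
- It satisfies the Poincaré inequality $\operatorname{Var}F\le\lambda^{-1}\|\partial F\|_{L^2}^2$.
- A centered 1-Lipschitz function has $L^q$ norm at most $C\sqrt{q/\lambda}$.

Upper bounds on $D^2H$ also pass to marginals, because the marginal Hessian is an averaged Hessian minus a covariance. In the same way, $D^2\sigma_L$ and $D^2\sigma_L^0$ lie between $0$ and $1$.

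**Lemma 3.** There is a function $\sigma$ with $\|\sigma_L-\sigma\|_\infty+\|\sigma_L^0-\sigma\|_\infty\le C\kappa/L$.

*Proof.* On $\mathbb T_{nL}$, let $\mathcal G'$ be the gradients of functions that vanish whenever some $x_i\equiv0\pmod L$. Its codimension $J$ in $\mathcal G$ is at most $C(nL)^d/L$.

Let $e^{-G_\xi}$ be the density of the projection of $\eta$ onto $\mathcal G\ominus\mathcal G'$, under the periodic Gibbs measure. The integral over $\mathcal G'$ factorizes over boxes, so
$$
\sigma_L^0(\xi)-\sigma_{nL}(\xi)=(nL)^{-d}\big(G_\xi(0)-G_0(0)\big).
$$
We have $\kappa^{-1}\le D^2G_\xi\le1$. The density has covariance at most $\kappa$, and it has mean zero by translation invariance. Jensen's inequality and the Gaussian entropy bound give
$$G_\xi(0)\le\int G_\xi e^{-G_\xi}\le\tfrac J2\log(2\pi e\kappa).$$
Integrating $e^{-G_\xi(y)}\ge e^{-G_\xi(0)-DG_\xi(0)\cdot y-|y|^2/2}$ gives $G_\xi(0)\ge\frac J2\log2\pi$.

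Hence $|\sigma_L^0-\sigma_{nL}|\le C\kappa/L$ for all $n\ge1$. Comparing both $\sigma^0_L$ and $\sigma^0_{L'}$ with $\sigma_{LL'}$ proves the claim for $\sigma_L^0$. Taking $n=1$ then proves it for $\sigma_L$. ∎

Convolving $U$ with a narrow Gaussian preserves (1) and changes $U$, $\sigma_L$ and $\sigma_L^0$ by a uniformly small amount. Bounds on distributional derivatives survive uniform limits. So, in proving Propositions 7 and 9 below, **we may assume that $U$ is smooth with bounded derivatives of every order $\ge2$.** This justifies all differentiations. No constant will depend on these extra bounds.

## 3. Smoothing the Hamiltonian

For $A\in\mathcal H$ and $z:\mathbb T_L\to\mathbb R^m$, define
$$
H(z)=\sum_xU(A(x)+\nabla z(x))+\tfrac12\|z\|_2^2,\qquad W(A)=-\log\int e^{-H(z)}\,dz .
$$
Let $\nu_A\propto e^{-H}dz$, with expectation $\langle\cdot\rangle$. Since $\nabla z\in\mathcal G$, Fubini's theorem gives
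$$
\int_{\mathcal G}e^{-W(\xi+\eta)}\,d\eta=(2\pi)^{mL^d/2}Z_L(\xi). \tag{2}
$$
Write $U'_x$ and $U''_x$ for $DU$ and $D^2U$ evaluated at $A(x)+\nabla z(x)$. Then
$$
DW(A)(x)=\langle U'_x\rangle,\qquad D^2W(A)(x,y)=\mathbf 1_{x=y}\langle U''_x\rangle-\operatorname{Cov}(U'_x,U'_y). \tag{3}
$$

**Lemma 4.** The following hold under $\nu_A$, and under $\nu_A$ conditioned on the values of $z$ on any set.

(i) If $F$ and $G$ depend on sets of sites at distance $r$, then
$$|\operatorname{Cov}(F,G)|\le Ce^{-cr}\|F\|_{L^2}\|\partial G\|_{L^2}.$$

(ii) Let $n\ge2$, and let $F_i$ depend on the sites within distance 1 of $x_i$. Suppose that $F_2,\dots,F_n$ are 1-Lipschitz, and that $F_1$ is 1-Lipschitz or bounded by 1. Then the joint cumulant satisfies
$$|\operatorname{cum}(F_1,\dots,F_n)|\le n^{Cn}\exp\big(-c\operatorname{diam}\{x_1,\dots,x_n\}/n\big).$$

*Proof.* (i) The Helffer–Sjöstrand formula [HS, NS] reads
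$$\operatorname{Cov}(F,G)=\langle\partial F\cdot(\mathcal L+D^2H)^{-1}\partial G\rangle,$$
where $\mathcal L=-\partial\cdot\partial+\partial H\cdot\partial\ge0$ acts on each component separately.

The matrix $K=1+4d-D^2H$ satisfies $0\le K\le4d$ and couples only sites at distance at most 1. With $R=(\mathcal L+1+4d)^{-1}$, we have $(\mathcal L+D^2H)^{-1}=\sum_jR(KR)^j$. Terms with $j<r$ do not contribute, so
$$
|\operatorname{Cov}(F,G)|\le\Big(\frac{4d}{1+4d}\Big)^r\|\partial F\|_{L^2}\|\partial G\|_{L^2}. \tag{4}
$$

For $r=0$, statement (i) follows from the Poincaré inequality. For $r\ge1$, let $F$ depend on $z_X$ and put $\tilde G=\langle G\mid z_X\rangle$. For a unit vector $v$ supported on $X$,
$$v\cdot\partial\tilde G=-\operatorname{Cov}(G,v\cdot\partial H\mid z_X).$$
The function $v\cdot\partial H$ is $(1+4d)$-Lipschitz and depends only on sites within distance 1 of $X$. So (4), applied to the conditional measure, gives $\|\partial\tilde G\|_{L^2}\le Ce^{-cr}\|\partial G\|_{L^2}$. Since $\operatorname{Cov}(F,G)=\operatorname{Cov}(F,\tilde G)$, the Cauchy–Schwarz and Poincaré inequalities give (i).

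(ii) Center the $F_i$. Split the indices into nonempty sets $I\ni1$ and $J$ whose points are at distance at least $\operatorname{diam}/n$ from each other. With $F_B=\prod_{i\in B}F_i$, the cumulant is the sum over partitions
$$\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\prod_{B\in\pi}\langle F_B\rangle.$$
The moment bounds give $\|F_B\|_{L^2}\le n^{C|B|}$. Together with (i), they also give
$$|\langle F_B\rangle-\langle F_{B\cap I}\rangle\langle F_{B\cap J}\rangle|\le n^{C|B|}e^{-c\operatorname{diam}/n}.$$
Replacing every moment by this product yields the joint cumulant of two independent families, which is zero. There are at most $n^n$ partitions, so (ii) follows. ∎

Put $\delta=(\kappa+4d)^{-1}$. We regard $D^{j+1}W(A)[v_1,\dots,v_j]$ as an element of $\mathcal H$.

**Lemma 5.** For every $A\in\mathcal H$:

(a) $\delta\le D^2W(A)\le1$.

(b) $|D^2W(A)(x,y)|\le Ce^{-c|x-y|}$.

(c) Let $j\ge1$, $L\ge2j+2$, $\theta_1,\dots,\theta_j\in\mathbb RE+\mathcal G$ and $v\in\mathcal H$. If $1/p=\sum_{i=0}^j1/p_i\le1$, then
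$$\|D^{j+2}W(A)[\theta_1,\dots,\theta_j,v]\|_p\le(2j)^{Cj}\|v\|_{p_0}\prod_{i=1}^j\|\theta_i\|_{p_i}.$$

*Proof.* The upper bound in (a) follows from (3). For the lower bound, note that $\kappa^{-1}\|\theta+\nabla u\|_2^2+\|u\|_2^2\ge\delta\|\theta\|_2^2$. Thus $H-\delta\|A\|_2^2/2$ is jointly convex in $(A,z)$, and Prékopa's theorem applies. Part (b) follows from (3) and Lemma 4.

For (c), we write each $\theta_i$ as a gradient plus a term supported on a hyperplane. We use a different hyperplane for each $i$.

Write $E=e\otimes e_n$ with $e\in\mathbb R^m$, and $\theta_i=t_iE+\nabla w_i$. Fix sites $x,y$. Choose distinct integers $r_1,\dots,r_j\in[L/4,3L/4]$ such that the hyperplanes $\Gamma_i=\{x':x'_n-x_n\equiv r_i\}$ avoid $y$. They also avoid $x$.

Let $\psi_i(x')$ be the representative of $x'_n-x_n$ in $(r_i-L,r_i]$. Then $\theta_i=\nabla u_i+\omega_i$, where
$$u_i=t_i\psi_ie+w_i-w_i(x),\qquad\omega_i=t_iL\,E\,\mathbf 1_{\Gamma_i}.$$

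Evaluate (3) at $A+\sum s_i\theta_i$ and substitute $z\mapsto z-\sum s_iu_i$. The observables $U''_x,U'_x,U'_y$ become independent of $s$. Because the $\Gamma_i$ are disjoint, the measure becomes proportional to $\exp(\sum_iY_i(s_i))\,\nu_A$, where $Y_i$ depends on no other $s_k$, $Y_i(0)=0$, and
$$Y_i'(0)=\sum_h\big(u_i(x+h)\cdot z(x+h)-\omega_i(x+h)\cdot U'_{x+h}\big).$$
Therefore
$$
\partial_{\theta_1}\cdots\partial_{\theta_j}D^2W(x,y)=\mathbf 1_{x=y}\operatorname{cum}\big(U''_x,Y_1'(0),\dots,Y_j'(0)\big)-\operatorname{cum}\big(U'_x,U'_y,Y_1'(0),\dots,Y_j'(0)\big).
$$

Since $\Gamma_i$ is at distance at least $L/4$ from $x$, the $h$-th summand of $Y_i'(0)$ has Lipschitz constant at most $C\lambda_i(x,h)$, where
$$\lambda_i(x,h)=|t_i||h|+|w_i(x+h)-w_i(x)|.$$
Since $t_iE$ is the spatial mean of $\theta_i$, we have $\|\lambda_i(\cdot,h)\|_{p_i}\le C|h|\,\|\theta_i\|_{p_i}$. By Lemma 4(ii), the value at $x$ of the field in (c) is bounded by
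$$(2j)^{Cj}\sum_{h_0,\dots,h_j}e^{-c\sum_i|h_i|/(j+2)^2}\,|v(x+h_0)|\prod_{i=1}^j\lambda_i(x,h_i).$$
Apply Minkowski's and Hölder's inequalities in $x$, and sum over the $h_i$. ∎

## 4. An $\ell^\infty$ estimate for the linearized dynamics

Let $P$ be the orthogonal projection onto $\mathcal G$, and let $B$ be a standard Brownian motion in $\mathcal H$. Define
$$
dA_t=-P\,DW(A_t)\,dt+\sqrt2\,P\,dB_t,\qquad A_0=\xi,\qquad a_t=D^2W(A_t). \tag{5}
$$
This is the Langevin dynamics for $e^{-W}$ on $\xi+\mathcal G$. By Lemma 5(a), two solutions driven by the same noise approach each other at rate $\delta$. Hence (2) gives
$$
\partial_E\sigma_L(\xi)=\lim_{t\to\infty}L^{-d}\,\mathbb E\,(E,DW(A_t)),\quad\text{locally uniformly in }\xi. \tag{6}
$$

For a functional $F$ of $B$, let $\dot F$ be its derivative when $B$ is shifted in the direction $\int_0^\cdot w$, where $\|w\|_{L^2(\mathbb R_+;\mathcal H)}=1$. Define the random variable $\operatorname{Lip}F=\sup_w\|\dot F\|_2$. For real $F$ and $q\ge2$, the Gaussian moment inequality [P] states that
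$$
\|F-\mathbb EF\|_{L^q}\le C\sqrt q\,\|\operatorname{Lip}F\|_{L^q}. \tag{7}
$$
Since $\partial_t\dot A=-Pa_t\dot A+\sqrt2Pw$ and $\dot A\in\mathcal G$, Lemma 5 gives
$$
\|\dot A_t\|_2\le\delta^{-1/2},\qquad\|\dot a_tv\|_2\le C\delta^{-1/2}\|v\|_\infty\quad(L\ge4). \tag{8}
$$

Define $\Phi(t,s)$ by $\partial_t\Phi=-Pa_t\Phi$ and $\Phi(s,s)=P$. Then
$$
\|\Phi(t,s)\|_{2\to2}\le e^{-\delta(t-s)},\qquad\|\Phi(t,s)\|_{\infty\to\infty}\le L^{d/2}e^{-\delta(t-s)}. \tag{9}
$$
Set $N=\kappa\log L$ and $T=\delta^{-1}d\log L$. Note that $N\ge2$ and $2/\delta\le T\le CN$.

**Proposition 6.** For all $q\ge2$, $0\le s\le t$ and $\xi\in\mathbb M$,
$$\big\|\,\|\Phi(t,s)\|_{\infty\to\infty}\big\|_{L^q}\le(qN)^{C\kappa}e^{-(t-s)/T}.$$
The same bound holds for the adjoint $\Phi(t,s)^*$.

*Proof.* We use only Lemma 5(a,b), the bound (8), and the invariance of the law of $(a_u)$ under spatial translations. These properties survive time reversal on $[s,t]$, which turns $\Phi$ into $\Phi^*$. So it suffices to treat $\Phi$.

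By (9), we may assume that $I=[s,t]$ has length at most $T$. Let $\ell=(qN)^{C_2\kappa}$. By (9) again, we may assume $L\ge N^{C_1}\ell$. The large constants $C_1,C_2$ are chosen in Steps 3 and 4, and the constants $C$ in Steps 1–4 do not depend on them.

**Step 1: the high-frequency flow.** Let $\Delta$ be the lattice Laplacian, acting on each component. Put
$$S=e^{\ell^2\Delta},\qquad Q=P(1-S^2)=\int_0^{2\ell^2}\nabla e^{\tau\Delta}\nabla^*\,d\tau,\qquad b_u=1-a_u .$$
The operators $P$ and $S$ commute, $\|Q\|_{2\to2}\le1$, and $\|b_u\|_{2\to2}\le1-\delta$. For $r\le u$ in $I$, define $\Psi(u,r)$ by
$$\partial_u\Psi=(-1+Qb_u)\Psi,\qquad\Psi(r,r)=1.$$

We use the standard bounds on the lattice heat kernel $p_\tau$, valid for $\tau\le2L^2$ and $0\le j\le3$:
$$
|\nabla^jp_\tau(x)|\le C(1+\tau)^{-(d+j)/2}e^{-c|x|/\sqrt{1+\tau}}. \tag{10}
$$
They show that the kernel of $Q$ satisfies $|\nabla Q(x)|\le C(1+|x|)^{-d-1}$, and hence Hörmander's condition. The tori are uniformly doubling, so the Calderón–Zygmund theorem [CW] gives $\|Q\|_{4\to4}\le C$.

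Thus $\|Qb_u\|_{4\to4}\le C$, while $\|Qb_u\|_{2\to2}\le1-\delta$. By the Riesz–Thorin theorem, $\|Qb_u\|_{p\to p}\le1$ for some $p>2$ with
$$\alpha:=d(1/2-1/p)\ge c/\kappa.$$
Consequently
$$
\|\Psi(u,r)\|_{2\to2}\le1,\qquad\|\Psi(u,r)\|_{p\to p}\le1. \tag{11}
$$

Let $\gamma=c\delta/\ell$ with $c$ small. By Schur's test and (10), conjugation by the weight $e^{\gamma|\cdot-y|}$ changes $Q$, in $\ell^2$ operator norm, by at most
$$\sum_x|Q(x)|(e^{\gamma|x|}-1)\le C\gamma\int_0^{2\ell^2}(1+\tau)^{-1/2}d\tau\le\delta/4.$$
It changes $b_u$ by at most $C\gamma\le\delta/4$. So the conjugated $Qb_u$, and hence the conjugated $\Psi$, are contractions on $\ell^2$.

By (10), the kernels of $S$ and $S^{1/2}$ have $\ell^2$ norm at most $C\ell^{-d/2}$ after multiplication by $e^{\gamma|\cdot|}$. Therefore, for $\vartheta\in\{\frac12,1\}$,
$$
|\Psi(u,r)(x,y)|\le e^{-\gamma|x-y|},\qquad|(S^\vartheta b_u\Psi(u,r)S^\vartheta)(x,y)|\le C\ell^{-d}e^{-\gamma|x-y|}. \tag{12}
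$$

**Step 2: the low-frequency operator is a contraction.** On $L^2(I;\mathcal H)$, with norm $\|\cdot\|$, define
$$(Mh)(u)=\int_s^uSb_u\Psi(u,r)S\,h(r)\,dr .$$
We claim that $\|M\|\le1-\delta$.

Let $g(u)=\int_s^u\Psi(u,r)Sh(r)\,dr$ and $f=bg$, so that $Mh=Sf$. Then $\partial_ug+g=Qf+Sh$ and $g(s)=0$, which gives $\|g\|\le\|Qf+Sh\|$.

Put $S'=(1-S^2)^{1/2}$. Then $Q=S'PS'$, and the map $(v,h)\mapsto S'v+Sh$ has norm 1. Hence
$$\|Sf\|^2+\|S'f\|^2=\|f\|^2\le(1-\delta)^2\big(\|S'f\|^2+\|h\|^2\big).$$
This implies $\|Sf\|\le(1-\delta)\|h\|$, as claimed.

**Step 3: inverting the averaged operator.** Let $\mathfrak h=L^2(I;\mathbb M)$, $\mathcal X=\ell^\infty(\mathbb T_L;\mathfrak h)$ and $\bar M=\mathbb EM$. We claim that
$$
\|P\|_{\infty\to\infty}+\|P\|_{\mathcal X\to\mathcal X}+\|(1-P\bar M)^{-1}\|_{\mathcal X\to\mathcal X}\le N^C. \tag{13}
$$

We need an elementary multiplier bound. Suppose that a periodic operator-valued symbol satisfies $\|\mu(0)\|\le K$ and
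$$\|\partial^\beta\mu(k)\|\le K|k|^{-|\beta|}\qquad\text{for }k\in[-\pi,\pi]^d\setminus\{0\},\ |\beta|\le d+1.$$
Then its kernel on $\mathbb T_L$ has $\ell^1$ norm at most $CK\log L$.

To see this, cut $\mu$ smoothly into dyadic pieces $|k|\sim2^{-j}$. By integration by parts, the $j$-th piece has a kernel on $\mathbb Z^d$ bounded by $CK2^{-jd}(1+2^{-j}|x|)^{-d-1}$. Periodization does not increase its $\ell^1$ norm. Only $O(\log L)$ pieces meet $\frac{2\pi}L\mathbb Z^d$, and the zero mode contributes at most $K$.

The symbol $\hat P$ acts on rows as the projection onto the vector $(e^{ik_n}-1)_{n\le d}$. It satisfies the hypothesis with $K=C$, which handles the first two terms in (13).

By translation invariance, $\bar M$ is a spatial convolution. It is the product of $S$ and the convolution operator with time kernel $\mathbb E[S^{1/2}b_u\Psi(u,r)S^{1/2}]$. Lift the spatial kernel of the latter to $\mathbb Z^d$, using representatives of minimal length. By (12), this extends the symbol of $\bar M$ to a smooth periodic function with
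$$\|\partial^\beta\hat M(k)\|\le N^C\ell^{|\beta|}e^{-c\ell^2|k|^2},\qquad|\beta|\le d+1.$$
In particular, $\hat M$ satisfies the multiplier hypothesis with $K=N^C$.

By Step 2, $\|\hat M\|\le1-\delta$ on $\frac{2\pi}L\mathbb Z^d$. For $C_1$ large, the gradient bound and $L\ge N^{C_1}\ell$ then give $\|\hat M\|\le1-\delta/2$ everywhere. So $(1-\hat P\hat M)^{-1}$ has norm at most $2/\delta$. By the Leibniz rule, it satisfies the multiplier hypothesis with $K=N^C$. This proves (13).

**Step 4: concentration.** An entry of the space-time kernel of $M$ has the form $F=(S_x,b_u\Psi(u,r)S_y)$. Here $S_x$ and $S_y$ are the images under $S$ of unit vectors at $x$ and $y$. By Duhamel's formula,
$$\dot F=(S_x,\dot b_u\Psi(u,r)S_y)+\int_r^u\big(S_x,b_u\Psi(u,u')Q\dot b_{u'}\Psi(u',r)S_y\big)\,du'.$$
Using (8), (11) and $\|\cdot\|_\infty\le\|\cdot\|_p$, we obtain
$$|\dot F|\le N^C\|S_x\|_2\|S_y\|_p\le N^C\ell^{-d-\alpha}.$$

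Put $q'=dq\log L$. The geometric mean of the bounds from (7) and (12) gives
$$\|F-\mathbb EF\|_{L^{q'}}\le(qN)^C\ell^{-d-\alpha/2}e^{-\gamma|x-y|/2}.$$
Bound the operator norm of $(M-\bar M)(x,y)$ on $\mathfrak h$ by its Hilbert–Schmidt norm, sum over $y$, and take the maximum over $x$. These operations cost factors $CT$, $C\gamma^{-d}$ and $L^{d/q'}\le e$, respectively. Thus
$$\big\|\,\|M-\bar M\|_{\mathcal X\to\mathcal X}\big\|_{L^{q'}}\le(qN)^C\ell^{-\alpha/2}.$$

Since $\alpha\ge c/\kappa$, we can choose $C_2$ so that, by (13) and Markov's inequality,
$$\|(1-P\bar M)^{-1}P(M-\bar M)\|_{\mathcal X\to\mathcal X}\le\tfrac12$$
with probability at least $1-e^{-q'}=1-L^{-dq}$. On this event, $\|(1-PM)^{-1}\|_{\mathcal X\to\mathcal X}\le N^C$.

**Step 5: conclusion.** Let $g(u)=\Phi(u,s)v$ and $h=PSbg$. Since $g\in\mathcal G$, we have
$$\partial_ug=-g+Pbg=-g+Qbg+Sh.$$
Hence
$$g(u)=\Psi(u,s)Pv+\int_s^u\Psi(u,r)Sh(r)\,dr,\qquad(1-PM)h=PSb\,\Psi(\cdot,s)Pv .$$
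By (12), $\|\Psi\|_{\infty\to\infty}\le(N\ell)^C$. On the event of Step 4, the second identity bounds $\|h\|_{\mathcal X}$. The first then gives $\|g(t)\|_\infty\le(N\ell)^C\|v\|_\infty$.

By (9), the complementary event contributes at most $L^{d/2}L^{-d}\le1$ to the $L^q$ norm. ∎

## 5. Proof of Theorem 1(a,b)

**Proposition 7.** If $K\ge2$ and $L\ge2K$, then $\|\partial_E^K\sigma_L\|_\infty\le(\kappa K\log L)^{C\kappa K}$.

*Proof.* Let $g_k(t)=\partial_E^kA_t\in\mathbb RE+\mathcal G$. Differentiating (5) gives
$$
g_1(t)=E-\int_0^t\Phi(t,s)a_sE\,ds. \tag{14}
$$
For $k\ge2$, Faà di Bruno's formula gives
$$g_k(t)=-\sum_{|\pi|\ge2}\int_0^t\Phi(t,s)\,D^{|\pi|+1}W(A_s)\big[g_{|J|}(s):J\in\pi\big]\,ds,$$
where $\pi$ runs over partitions of $\{1,\dots,k\}$.

For $k<K$, put $p_k=2K/(2k-1)$ and $x_k=\sup_t\|\,\|g_k(t)\|_\infty\|_{L^{p_k}}$. If $|\pi|\ge2$, then
$$\frac1{2K}+\sum_{J\in\pi}\frac1{p_{|J|}}\le\frac1{p_k}.$$
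Apply Hölder's inequality, Lemma 5(c), and Proposition 6 with $q=2K$. For $R=(KN)^{C\kappa}$, we obtain
$$x_1\le R,\qquad x_k\le\sum_{|\pi|\ge2}R^{|\pi|-1}\prod_{J\in\pi}x_{|J|}.$$

By induction, $x_k\le c_kR^{2k-1}$. Here $c_k$ counts the rooted trees with $k$ labelled leaves in which every internal vertex has at least two children. Such a tree has fewer than $2k$ vertices, so $c_k\le(2k)^{2k}$.

One more application of Faà di Bruno's formula and Lemma 5 gives
$$\big|\partial_E^{K-1}L^{-d}\,\mathbb E(E,DW(A_t))\big|\le(KR)^{CK},$$
uniformly in $t$ and $\xi$. The claim follows from (6). ∎

The following classical form of interpolation removes the logarithms and supplies the mixed derivatives.

**Lemma 8.** Let $f$ be continuous on $\mathbb M$. Suppose that $\|f\|_\infty\le\varepsilon$, and that $\|\partial_E^Kf\|_\infty\le\varepsilon\rho^K$ for every $E$ in the sense of distributions. Then $f\in C^{K-1}$, and $\|D^kf\|_\infty\le C\varepsilon(C\rho)^k$ for $k<K$. The constant $C$ does not depend on $K$.

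*Proof.* Take a Schwartz function $\chi$ on $\mathbb R$ whose Fourier transform equals 1 on $[-1,1]$ and is supported in $[-2,2]$. Let $J_R^E$ be convolution with $R\chi(R\,\cdot)$ in the direction $E$.

The operator $1-J^E_{R/2}$ is $\partial_E$ followed by convolution with a function of $L^1$ norm $C/R$. Also, $1-J_R^E=(1-J_R^E)(1-J^E_{R/2})^K$. So $J_R=\prod_EJ_R^E$ satisfies
$$\|f-J_Rf\|_\infty\le C\varepsilon(C_0\rho/R)^K$$
for some $C_0=C_0(d,m)$.

With $R_j=2^jC_0\rho$, write $f=J_{R_0}f+\sum_{j\ge0}(J_{R_{j+1}}-J_{R_j})f$. By Bernstein's inequality, the $k$-th derivatives of the first term are at most $C\varepsilon(CR_0)^k$. Those of the $j$-th summand are at most $C\varepsilon(CR_j)^k2^{-jK}$. These bounds are summable for $k<K$. ∎

Now let $k\ge2$ and $L\ge8k$. Put $K=k+\lceil\log L\rceil$, so that $L\ge2K$.

Apply Lemma 8 to $f=\sigma_L-\sigma_{2L}$ with $\varepsilon=C\kappa/L$, using Lemma 3 and Proposition 7. Since $\varepsilon^{-1/K}\le e$, we may take $\rho=(\kappa K)^{C\kappa}$. We obtain
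$$\|D^k(\sigma_L-\sigma_{2L})\|_\infty\le L^{-1}\big(\kappa(k+\log L)\big)^{C\kappa k}.$$
Sum this over $L,2L,4L,\dots$, using $\sum_{j\ge0}2^{-j}(1+j)^n\le(Cn)^n$ for $n\ge1$. It follows that $\sigma_L-\sigma$ is $C^k$ and satisfies the bound in (b).

Next let $\varphi$ be the standard Gaussian density on $\mathbb M$. Since $0\le D^2\sigma_L\le1$, we have
$$\|\sigma_L-\sigma_L*\varphi\|_\infty\le C,\qquad\|D^k(\sigma_L*\varphi)\|_\infty\le(Ck)^k.$$
Apply Proposition 7 and Lemma 8 to $\sigma_L-\sigma_L*\varphi$, with $K=k+1$. This shows that $\sigma_L\in C^k$ and $\|D^k\sigma_L\|_\infty\le(\kappa k\log L)^{C\kappa k}$.

This completes (b). Taking $L=8k$ gives (a). ∎

## 6. Proof of Theorem 1(c)

By (b), it suffices to prove the following for large $L$. In this section, constants may also depend on $\kappa$.

**Proposition 9.** $\|D^2\sigma_L^0-D^2\sigma_L\|_\infty\le CL^{-1}(\log L)^C$.

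*Proof.* Define $W_0$ like $W$, but integrate only over those $z$ that vanish on $\Gamma$. Formulas (2) and (3) and Lemma 5(a,b) have the same proofs for $W_0$, $\mathcal G_0$ and $Z_L^0$.

Let $P_0$ be the projection onto $\mathcal G_0$. Let $A_t^0$ solve (5) with $P_0,W_0$ in place of $P,W$, driven by the same $B$. Put
$$a^0=D^2W_0(A^0),\qquad\tilde a=D^2W(A^0),\qquad g=\partial_EA,\qquad g^0=\partial_EA^0,$$
$$X=A^0-A,\qquad Y=g^0-g .$$
Both $X$ and $Y$ lie in $\mathcal G$. Let $n=L^{d-1}$. The projection $\Pi=P-P_0$ has rank at most $Cn$ and annihilates constant fields.

For a random variable $F$ and a number $y$, write $F\lesssim y$ if $\|F\|_{L^q}\le C_q(\log L)^{C_q}y$ for every $q<\infty$. These bounds are uniform in $L$, $\xi$ and all time parameters. By (6) and its Dirichlet analogue, it suffices to show that, for all $E,E'$,
$$
|(E',a_t^0g_t^0-a_tg_t)|\lesssim n. \tag{15}
$$

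**Step 1: tame fields.** Call an $\mathcal H$-valued functional $F$ of $B$ *tame* if it commutes with spatial translations and $\|F\|_\infty+\operatorname{Lip}F\lesssim1$.

For such $F$, the mean $\mathbb EF$ is a constant field. Applying (7) to the coordinates of $F$ in an orthonormal basis of the range of $\Pi$ gives
$$
\|\Pi F\|_2\lesssim\sqrt n. \tag{16}
$$

The field $A_t-\xi$ has mean zero, so it is tame by (7), (8) and a union bound. If $F$ is tame, then so are
$$a_tF,\qquad e^{(t-s)/T}\Phi(t,s)F,\qquad e^{(t-s)/T}\Phi(t,s)^*F.$$
Their sup norms are controlled by Lemma 5(b) and Proposition 6. For their derivatives, use also (8), (9), the inequality $\delta\ge2/T$, and the identity
$$\dot\Phi(t,s)=-\int_s^t\Phi(t,u)\,\dot a_u\,\Phi(u,s)\,du.$$

By (14), $g_t$ is tame. By Lemma 5(c) with $j=1,2$, the field $D^3W(A_t)[g_t,F]$ is tame whenever $F$ is.

**Step 2: comparing $W_0$ with $W$.** Fix $A'\in\mathcal H$, and let $\langle\cdot\rangle^{\bar z}$ denote $\nu_{A'}$ conditioned on $z_\Gamma=\bar z$. The derivatives of $W_0$ are given by (3) under $\langle\cdot\rangle^0$. Moreover,
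$$
\partial_{\bar z}\langle F\rangle^{\bar z}=\langle\partial_{z_\Gamma}F\rangle^{\bar z}-\operatorname{Cov}^{\bar z}(F,\partial_{z_\Gamma}H). \tag{17}
$$

For $\|v\|_2=1$, the function $F=\sum_xv(x)\cdot U'_x$ is $C$-Lipschitz. So (17) is bounded by $C$, by the Poincaré inequality. Hence
$$\|(DW_0-DW)(A')\|_2\le C\langle\|z_\Gamma\|_2\rangle.$$
Each coordinate of $z$ has variance at most 1, and integration by parts gives $\langle z\rangle=-\nabla^*DW(A')$. This mean vanishes for $A'=\xi$. Lemma 5(a,b) therefore yields
$$
\|(DW_0-DW)(A')\|_2\le C\sqrt n\,(1+\|A_t-\xi\|_\infty)+C\|A'-A_t\|_2. \tag{18}
$$

Let $w(x)=\sum_y|(D^2W_0-D^2W)(A')(x,y)|$, which is at most $C$. Put $r=(\log L)^2$. We claim that, if $\operatorname{dist}(x,\Gamma)>r$, then
$$
|(DW_0-DW)(A')(x)|+w(x)\le Ce^{-cr}(L+\|A'-\xi\|_2)^C. \tag{19}
$$
The terms with $|x-y|>r/2$ are covered by Lemma 5(b). For the others, let $F$ be an entry of $U''_x$, of $U'_x-DU(\xi)$ or of $U'_y-DU(\xi)$, or a product of two such entries. By Lemma 4(i), (17) is bounded by $Ce^{-cr}(\langle F^2\rangle^{\bar z})^{1/2}$.

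We have $1\le D^2H\le1+4d$ and $\|\partial H(0)\|_2\le C\|A'-\xi\|_2$. So the conditional moments of $z$ are polynomially bounded in $L+\|A'-\xi\|_2+\|\bar z\|_2$. Likewise, its unconditional moments are polynomially bounded in $L+\|A'-\xi\|_2$. Integrating (17) from $0$ to $z_\Gamma$, averaging under $\nu_{A'}$, and using (3) proves (19).

**Step 3: energy estimates.** Suppose that $\zeta_t\in\mathcal G$, $\zeta_0=0$, and $\partial_tP_0\zeta=-P_0(\hat a\zeta+f)$ with $\delta\le\hat a\le1$. Testing with $P_0\zeta$ gives
$$
\|\zeta_t\|_2\le\|\Pi\zeta_t\|_2+\int_0^te^{-\delta(t-s)}\big(\|\Pi\zeta_s\|_2+\|f_s\|_2\big)\,ds. \tag{20}
$$

The noise cancels in $P_0X$, so
$$\partial_tP_0X=-P_0\big(DW_0(A^0)-DW(A)\big),\qquad\partial_tP_0Y=-P_0(a^0g^0-ag).$$
Also $\Pi X=-\Pi(A-\xi)$ and $\Pi Y=-\Pi g$, and (16) controls both.

Apply (20) to $X$ with $\hat a=\int_0^1D^2W_0(A+uX)\,du$ and $f=(DW_0-DW)(A)$. By (18), $\|X\|_2\lesssim\sqrt n$.

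Now take $A'=A^0_t$ in (18) and (19). At most $Crn$ sites lie within distance $r$ of $\Gamma$, so
$$
\|(DW_0-DW)(A^0)\|_p+\|w\|_p\lesssim n^{1/p},\qquad p=1,2. \tag{21}
$$
By Lemma 5(c),
$$\|(a^0-a)g\|_2\le(\|w\|_2+C\|X\|_2)\|g\|_\infty\lesssim\sqrt n.$$
So (20) with $\hat a=a^0$ gives $\|Y\|_2\lesssim\sqrt n$.

**Step 4: duality.** Suppose that $\zeta_t\in\mathcal G$, $\zeta_0=0$, and
$$\partial_tP_0\zeta=-P_0(a\zeta+f),\qquad\|\zeta_t\|_2+\|f_t\|_2\lesssim\sqrt n.$$
Suppose also that $|(G,f_t)|\lesssim n$ for all tame $G$. We claim that $|(F,\zeta_t)|\lesssim n$ for all tame $F$.

Put $G_s=\Phi(t,s)^*F\in\mathcal G$, so that $\partial_sG=PaG$ and $G_t=PF$. Then, pathwise,
$$\partial_s(G,P_0\zeta)=-(\Pi aG,\zeta)+(\Pi G,a\zeta+f)-(G,f).$$
By Step 1 and the hypotheses, each term is $\lesssim ne^{-(t-s)/T}$. Integrate in $s$ and use
$$(F,\zeta_t)=(G_t,P_0\zeta_t)+(\Pi F,\zeta_t).$$
This proves the claim.

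**Step 5: conclusion.** First apply Step 4 to $\zeta=X$, with
$$f=(DW_0-DW)(A^0)+\big(DW(A^0)-DW(A)-aX\big).$$
The second term has $\ell^2$ norm at most $2\|X\|_2$. By Lemma 5(c), it has $\ell^1$ norm at most $C\|X\|_2^2$. Together with (21), this gives $\|f\|_2\lesssim\sqrt n$ and $\|f\|_1\lesssim n$. Hence
$$|(F,X_t)|\lesssim n\quad\text{for all tame }F. \tag{22}$$

Next take $\zeta=Y$, with $f=(a^0-a)g^0$. By Step 3, $\|f\|_2\lesssim\sqrt n$. Write $f=D^3W(A)[X,g]+f'$, where
$$f'=(a^0-\tilde a)(g+Y)+(\tilde a-a)Y+\big((\tilde a-a)g-D^3W(A)[X,g]\big).$$
By the symmetry of the kernels and Lemma 5(c),
$$\|f'\|_1\le\|w\|_1\|g\|_\infty+\|w\|_2\|Y\|_2+C\|X\|_2\|Y\|_2+C\|X\|_2^2\|g\|_\infty\lesssim n.$$
For tame $G$, Step 1 and (22) give
$$|(G,D^3W(A)[X,g])|=|(D^3W(A)[g,G],X)|\lesssim n.$$
So $|(G,f)|\lesssim n$ for all tame $G$, and Step 4 applies to $Y$.

Finally, $(E',a^0g^0-ag)=(aE',Y)+(E',f)$, and both $aE'$ and $E'$ are tame. This proves (15). ∎

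## 7. Proof of Theorem 2

Fix a ball $\mathcal B$ of tilts centered at $0$. Constants may now depend on $V$ and $\mathcal B$.

For a large integer $R$, let $V_R\in C^{1,1}$ agree with $V$ on $[-R,R]$, and set $V_R''=\lambda(1+R)^{r-2}$ outside this interval. Both $\|V_R''\|_\infty$ and the ellipticity ratio of $V_R$ are at most $CR^{|r-2|}$. By Theorem 1(a), its surface tension $\sigma^{(R)}$ satisfies
$$
\|D^k\sigma^{(R)}\|_\infty\le\exp\big(C_kR^{|r-2|}\log R\big),\qquad k\ge2. \tag{23}
$$

To estimate the truncation error, consider the periodic Gibbs measure with tilt $\xi\in\mathcal B$ and potential $V^s=(1-s)V_R+sV$, where $s\in[0,1]$. Let $e^{-\Theta}$ be the density of the edge variable $X=\xi_i+\eta_i(0)$. Its mean is $\xi_i$. Prékopa's theorem, applied to the weights of all the other edges, shows that $\Theta-V^s$ is convex. Hence
$$\Theta(\pm R)+\Theta(\xi_i)-2\Theta\Big(\frac{\pm R+\xi_i}2\Big)\ge cR^r .$$

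A log-concave density on $\mathbb R$ is at most $e$ times its value at its mean [Fr]. So $\Theta(\xi_i)\le\min\Theta+1$, and therefore $\Theta(\pm R)-\Theta(\xi_i)\ge cR^r-2$. For $R$ large, convexity shows that $\Theta$ is minimized at some $t_0\in(-R,R)$, and that
$$\Theta(t)-\Theta(t_0)\ge cR^{r-1}|t|\qquad\text{for }|t|\ge R.$$

For $t\ge t_0$ and $u\ge0$, convexity also gives $\Theta(t+u)-\Theta(t_0+u)\ge\Theta(t)-\Theta(t_0)$. Thus $\mathbb P(X>t)\le e^{\Theta(t_0)-\Theta(t)}$. The left tail is treated in the same way, so
$$\mathbb P(|X|>t)\le2e^{-cR^{r-1}t}\qquad\text{for }t\ge R.$$

The function $V-V_R$ vanishes on $[-R,R]$ and is polynomially bounded, uniformly in $R$. Hence $\mathbb E|(V-V_R)(X)|\le Ce^{-cR^r}$. Differentiating $\log Z_L$ in $s$ now gives
$$\sup_{\mathcal B}|\sigma_L-\sigma_L^{(R)}|\le Ce^{-cR^r},$$
uniformly in $L$. So $\sigma=\lim\sigma_L$ exists and equals $\lim\sigma^{(R)}$ on $\mathcal B$. Moreover, $f_R=\sigma^{(R+1)}-\sigma^{(R)}$ is bounded by $Ce^{-cR^r}$ there.

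On $\mathcal B$ we have the interpolation inequality
$$\|D^kf\|_\infty\le C_k\big(\|f\|_\infty+\|f\|_\infty^{1/2}\|D^{2k}f\|_\infty^{1/2}\big).$$
Together with (23), it gives
$$\sup_{\mathcal B}|D^kf_R|\le\exp\big(-cR^r+C_kR^{|r-2|}\log R\big).$$
Since $r>1$, we have $|r-2|<r$. These bounds are therefore summable in $R$ for every $k$, and $\sigma\in C^\infty(\mathcal B)$. ∎
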